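\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,amsthm,amsmath,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\uhp}{\mathbb{H}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fy}{\mathfrak{y}}
\newcommand{\fq}{\mathfrak{q}}
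\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Norm}{N}

\begin{document}

\title[A converse to the algebraicity conjecture]{A converse to the algebraicity conjecture of Gross and Zagier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11G18, 11G15, 11F37, 14C25}

\begin{abstract}
Gross and Zagier predicted that a combination of Hecke translates of a higher Green function has logarithms of algebraic numbers as its CM values, provided that the combination annihilates cusp forms. We prove that this condition is necessary. For the full modular group, if the CM values are such logarithms, obey Shimura reciprocity and have bounded denominators at one sufficiently large prime, then the combination annihilates cusp forms. More precisely, a CM cycle whose Green function has such values has trivial $\ell$-adic Abel--Jacobi class. The proof rests on an explicit reciprocity law, which expresses power residue symbols of the numbers of Gross and Zagier through the Galois cohomology classes of CM cycles.
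\end{abstract}

\maketitle

\section{Introduction}

Fix a positive integer $j$ and put $k=2j+2$. For $m\geq 1$ and $z_1,z_2$ in the upper half-plane $\uhp$, let
\[
G_{j+1}^m(z_1,z_2)=-2\sum_{\substack{\gamma\in \Mat_2(\Z)\\ \det\gamma=m}}
Q_{j}\left(1+\frac{|z_1-\gamma z_2|^2}{2\Im (z_1) \Im (\gamma z_2)}\right),
\]
where $Q_j$ is the Legendre function of the second kind. The function $G_{j+1}=G_{j+1}^1$ is the higher Green function of weight $k$ for $\SL_2(\Z)$, and $G^m_{j+1}$ is its $m$-th Hecke translate. To a Hecke operator $t=\sum_m\lambda_mT_m$, a finite sum with $\lambda_m\in\Z$, we attach
\[
G_{j+1,t}=\sum_m \lambda_m m^j\, G^m_{j+1}.
\]
We say that $(z_1,z_2)$ \emph{avoids} $t$ if there is no isogeny between the corresponding elliptic curves whose degree $m$ satisfies $\lambda_m\neq 0$. At such a pair $G_{j+1,t}$ is finite.

We call $t$ a \emph{relation} if it annihilates the space $S_k$ of cusp forms of weight $k$ for $\SL_2(\Z)$. By Serre duality, this means that $\sum_m\lambda_me(-m\tau)$ is the principal part of a weakly holomorphic modular form $f\in M^!_{-2j}$.

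\subsection{The algebraicity conjecture and its converse}

For a discriminant $d<0$, let $\calO_d$ be the quadratic order of discriminant $d$, and let $H_d\subset\C$ be its ring class field. Let $z_1,z_2$ be CM points of discriminants $d_1,d_2$. Gross and Zagier conjectured that for a relation $t$ one has
\begin{equation}\label{eq:gz}
(d_1d_2)^{j/2}\,G_{j+1,t}(z_1,z_2)=\frac{\#\calO_{d_1}^\times\cdot\#\calO_{d_2}^\times}{4}\,\log|\alpha|
\end{equation}
with $\alpha\in H_{d_1}H_{d_2}$, see \cite[Chapter V.4]{GZ} and \cite[Conjecture 1.1]{BEY}. Averaged versions and special cases were proved in \cite{GKZ,Me,Vi,BEY,Li}. Bruinier, Li and Yang \cite{BLY} completed the proof of algebraicity, up to a denominator which may depend on the discriminants. In the precise forms of these results, such as \cite[Theorems 1.2 and 6.1]{BEY}, conjugate pairs of CM points give conjugate numbers $\alpha$.

These works do not decide whether $t$ has to be a relation. The question cannot be settled by inspecting a single value. The averaged values involve central derivatives of $L$-functions, and it is not known that these differ from logarithms of algebraic numbers. Our main result shows that, once denominators are controlled, algebraicity characterizes relations.

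If $z_1,z_2$ have CM by the same field $K$, we write $H_{d_1,d_2}$ for the ring class field of the order $\calO_{d_1}\cap\calO_{d_2}$. It contains $H_{d_1}H_{d_2}$.

\begin{theorem}\label{thm:main}
Let $t$ be a Hecke operator and let $\ell>k$ be a prime. The following are equivalent.
\begin{enumerate}
\item[(i)] The operator $t$ is a relation.
\item[(ii)] For every pair $(z_1,z_2)$ of CM points which have the same CM field $K$, avoid $t$, and satisfy $\ell\nmid d_1d_2$, there are an $\alpha\in H_{d_1,d_2}^\times$ and a positive integer $r$ prime to $\ell$ such that
\begin{equation}\label{eq:alg}
G_{j+1,t}(z_1^\sigma,z_2^\sigma)=\frac1r\log|\alpha^\sigma|
\qquad\text{for all }\sigma\in\Gal(H_{d_1,d_2}/K).
\end{equation}
\item[(iii)] For every pair as in {\rm (ii)} there are $\alpha\in H_{d_1,d_2}^\times$ and $r\in\Z_{>0}$ satisfying \eqref{eq:alg}, with $\ord_\ell(r)$ bounded independently of the pair.
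\end{enumerate}
\end{theorem}

The implication (i)$\Rightarrow$(ii) refines \cite[Theorem 7]{Vi} and \cite[Theorem 6.1]{BEY}. The main point is (iii)$\Rightarrow$(i). It has the following immediate consequence.

\begin{corollary}
If \eqref{eq:gz} holds for all CM pairs avoiding $t$, compatibly with Galois conjugation, then $t$ is a relation. The function $G_{j+1}$ itself has property {\rm (iii)} if and only if $j\in\{1,2,3,4,6\}$.
\end{corollary}

\subsection{Green functions and Abel--Jacobi classes}

By Abel's theorem, a divisor of degree zero on a curve is torsion in the Jacobian exactly when a multiple of its Green function is the logarithm of the absolute value of a rational function. In weight $k>2$ divisors are replaced by CM cycles on a Kuga--Sato variety, and $G_{j+1}$ gives their archimedean height pairing \cite[Proposition 3.4.1]{Zh}. There is no longer a rational function, but one can still ask for algebraic values at CM points.

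Let $V$ be the self-dual $\ell$-adic Galois representation attached to $S_k$. An integral combination $\fz$ of CM points of discriminant $d$ has an Abel--Jacobi class $\kappa(\fz)\in H^1(H_d,V)$, see Section \ref{sec:cycles}. These are the classes of Nekov\'a\v r's Euler system \cite{Ne}. We deduce Theorem \ref{thm:main} from a statement about one cycle at a time.

\begin{theorem}\label{thm:abel}
Let $t$ be a Hecke operator, $\ell>k$ a prime, and $\fz$ an integral combination of CM points of discriminant $d$. Put $K=\Q(\sqrt d)$. Let $z_2$ run through the CM points of $K$ with $\ord_\ell(d_2)=\ord_\ell(d)$ such that $(z_1,z_2)$ avoids $t$ for all $z_1$ in the support of $\fz$. Assume that for each such $z_2$ there are $\alpha\in H_{d,d_2}^\times$ and $r\in\Z_{>0}$ with
\[
G_{j+1,t}(\fz^\sigma,z_2^\sigma)=\frac1r\log|\alpha^\sigma|
\qquad\text{for all }\sigma\in\Gal(H_{d,d_2}/K),
\]
and that $\ord_\ell(r)$ is bounded. Then $t\,\kappa(\fz)=0$ in $H^1(H_d,V)$.
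\end{theorem}

The case $t=T_1$ is allowed, and $\fz$ may be a single point or a Heegner divisor of fundamental discriminant twisted by a genus character. If $r$ itself is bounded, the conclusion holds for all $\ell>k$ at once.

\begin{remark}
One expects more, namely that a CM cycle is trivial as soon as its real height pairings vanish, and that a cycle of nonzero height has nonzero class $\kappa$. We do not prove either statement. The real height sees only the sum of the archimedean values over $\sigma$, whereas Theorem \ref{thm:abel} uses each conjugate. Moreover, Theorem \ref{thm:main} is not a transcendence result, since it does not exclude \eqref{eq:alg} with unbounded $\ord_\ell(r)$.
\end{remark}

\subsection{A reciprocity law}

If $t$ is a relation, the cycle $t\fz$ has trivial class. Its trivialization can be evaluated on a second CM cycle $\fz'$, which gives an element $\eps(t\fz,\fz')$ of the $\ell$-adic completion of the multiplicative group of a ring class field. For points of equal discriminant we show in Theorem \ref{thm:comp} that this is the number of Gross and Zagier, up to a fixed exponent and a factor coming from $\Q$.

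Now let $q$ be a prime which is inert in $K$, such that $\ell^\nu$ divides both $q+1$ and the operator $T_q$ on $S_k$. Then there is a relation of the form $t_q=T_q-\ell^\nu t_0$. For cycles in general position we prove in Theorem \ref{thm:rec} that the $\ell^\nu$-th power residue symbol at a prime $\fq\mid q$, written additively, is given by
\begin{equation}\label{eq:recintro}
\left(\frac{\eps(t_q\fz,\fz')}{\fq}\right)_{\ell^\nu}
=\pm\big\langle \Fr_q\cdot\kappa(\fz)(\Fr_q^2),\ \kappa(\fz')(\Fr_q^2)\big\rangle .
\end{equation}
Here $\Fr_q$ is a Frobenius element and the bracket is the Poincar\'e pairing modulo $\ell^\nu$.

This explains Theorem \ref{thm:abel}. The cycle $T_q\fz'$ is a trace from an extension which is totally ramified at $\fq$. If the Green function of $\fz$ has algebraic values, then the number on the left hand side of \eqref{eq:recintro} is essentially a norm from that extension times an $\ell^\nu$-th power. Its symbol therefore has bounded order. If $\kappa(\fz)\neq0$, the Chebotarev theorem gives right hand sides of unbounded order.

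Several ingredients are borrowed. The use of Rankin--Cohen brackets to pass from higher Green functions to Borcherds products is due to Viazovska \cite{Vi}. Higher Green functions are viewed as regulators of extension classes in \cite{Me,DK,BF}. Graphs of isogenies are restricted to $X_0(N)$ in Du's proof of the modularity of Heegner cycles in Chow groups \cite{Du}; we use a cohomological version of this device, but none of his results. The Frobenius computation in Section \ref{sec:rec} is modelled on that of Kolyvagin, see \cite{Gr,Ne}. In weight two, symbols like \eqref{eq:recintro} occur in the refined height pairings of \cite{MT,Da}.

The paper is organized as follows. In Section \ref{sec:borcherds} we express CM values by modular functions on $X_0(N)$ and prove (i)$\Rightarrow$(ii). In Section \ref{sec:etale} we identify the resulting numbers in \'etale cohomology. Section \ref{sec:rec} contains the reciprocity law, and Section \ref{sec:converse} the proofs of Theorems \ref{thm:abel} and \ref{thm:main}.

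\section{CM values and Borcherds products}\label{sec:borcherds}

In this section $t=\sum\lambda_mT_m$ is a relation, and $f=\sum_m c(m)e(m\tau)\in M^!_{-2j}$ is the form with $c(-m)=\lambda_m$ for $m>0$. All $c(m)$ are integers. To see this, multiply $f$ by a large power $\Delta^n$ of the discriminant function and use the integral echelon basis of $M_{12n-2j}$, a space of dimension at most $n$.

\subsection{Theta lifts}

We follow the conventions of \cite[Sections 2 and 6]{BEY}. Let $L=\Mat_2(\Z)$ with the quadratic form $Q=\det$. A point $z=(z_1,z_2)\in\uhp^2$ determines a negative plane in $L_\R$, and we write $x_z$ and $x_{z^\perp}$ for the projections of $x\in L_\R$. Let
\[
\theta_L(\tau,z)=v\sum_{x\in L}e\big(Q(x_{z^\perp})\tau+Q(x_z)\bar\tau\big),\qquad \tau=u+iv.
\]
If $z$ avoids $t$, then by \cite[Section 6.1]{BEY}
\begin{equation}\label{eq:lift}
G_{j+1,t}(z_1,z_2)=-\frac{1}{(4\pi)^j}\int^{\mathrm{reg}}(R^jf)(\tau)\,\theta_L(\tau,z)\,d\mu(\tau),
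\end{equation}
where $R$ is the Maass raising operator and the integral is over $\SL_2(\Z)\backslash\uhp$. If $E_1,E_2$ are the elliptic curves corresponding to $z_1,z_2$, then $L\cap z^\perp$ is the lattice $\Hom(E_1,E_2)$ with the degree form.

The trace of $\Sym^{2j}$ of a $2\times2$ matrix with trace $s$ and determinant $m$ is
\[
U(s,m)=\sum_{n=0}^j\binom{j+n}{2n}s^{2n}(-m)^{j-n}.
\]
Let $\varphi\in L$ be primitive of norm $N>0$, and assume that $\lambda_{a^2N}=0$ for all $a\geq1$. After applying an element of $\SL_2(\Z)^2$ we may take $\varphi=\operatorname{diag}(N,1)$. Then $L_\varphi=L\cap\varphi^\perp$ is the lattice of signature $(1,2)$ in \cite[Section 6.2]{BEY}, with discriminant group $\Z/2N\Z$. Its Shimura variety is the curve $z_1=Nz_2$, that is, the modular curve $Y_0(N)$ of cyclic isogenies of degree $N$. Put
\[
F_N(\tau)=\sum_{s\in\Z}\sum_{m\in\Z}c(-m)\,U(s,mN)\,e\Big(\Big(\frac{s^2}{4N}-m\Big)\tau\Big)\phi_{s\bmod 2N}.
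\]

For weights $-2j$ and $w$, the $j$-th Rankin--Cohen bracket multiplies the product of $e(-m\tau)$ and $e(y\tau)$ by
\begin{equation}\label{eq:rc}
\sum_{n=0}^j\binom{j+n}{n}\binom{w+j-1}{j-n}y^n(-m)^{j-n}.
\end{equation}
For $w=1/2$ and $y=s^2/4N$ this equals $(4N)^{-j}\binom{2j}{j}U(s,mN)$. Hence $F_N$ is a multiple of $[f,\theta_{\Z\varphi}]_j$. It is therefore a weakly holomorphic modular form of weight $1/2$ with representation $\bar\rho_{L_\varphi}$. Its coefficients are integers, its components of indices $s$ and $-s$ agree, and its coefficient of index $(0,0)$ vanishes.

By \cite[Theorem 13.3]{Bo1} and \cite{Bo2}, see also \cite[Theorem 6.1]{BO}, we have
\begin{equation}\label{eq:bor}
\int^{\mathrm{reg}}\langle F_N(\tau),\theta_{L_\varphi}(\tau,z)\rangle\,d\mu(\tau)=-\log|\psi_N(z)|^2
\end{equation}
away from the singularities. Here $\psi_N$ is the square of the Borcherds product of $F_N$. It is a meromorphic modular function for $\Gamma_0(N)$ with a character of finite order, and it has an expansion
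\begin{equation}\label{eq:prod}
\psi_N(z)=e(\rho z)\prod_{n\geq1}(1-e(nz))^{c_n},\qquad \rho\in\Q,\quad c_n\in\Z .
\end{equation}
In particular, $\psi_N$ defines an element of $\Q(X_0(N))^\times\otimes\Q$. The function $|\psi_N|$ is invariant under the Fricke involution. The order of $\psi_N$ at a point of $\uhp$ which represents an isogeny $\varphi\colon E_1\to E_2$ is
\begin{equation}\label{eq:order}
\sum_{0\neq x\in\Hom(E_1,E_2)}\lambda_{\deg x}\,U\big(\tr(\hat\varphi x),\,N\deg x\big).
\end{equation}

The proof of the next lemma adapts an argument from \cite[Chapter II]{Ma}.

\begin{lemma}\label{lem:integral}
If $\ell$ is a prime not dividing $6N$, then $\psi_N\in\Q(X_0(N))^\times\otimes\Z_{(\ell)}$.
\end{lemma}

\begin{proof}
Let $n$ be minimal with $h=\psi_N^n\in\Q(X_0(N))$, and suppose that $\ell\mid n$. By \eqref{eq:prod}, the function $h$ has a nonzero reduction $\bar h$ modulo $\ell$, and $d\log\bar h$ is a meromorphic form of weight $2$ with constant Fourier expansion. If it were nonzero, its $(\ell-1)/2$-th power would be a constant multiple of the Hasse invariant. This is impossible, because $\ell\geq5$ and the Hasse invariant has simple zeros. Hence $\bar h$ is an $\ell$-th power.

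The orders of $h$ at the points of $Y_0(N)$ are divisible by $\ell$. The same now holds at the cusps, since their reductions are distinct from each other and from those of CM points. Thus $\operatorname{div}(h)=\ell D$, and the class of $D$ is a rational torsion point of $J_0(N)$ with trivial reduction modulo $\ell$. As $\ell>2$, this class is zero. It follows that $\psi_N^{n/\ell}\in\Q(X_0(N))$, contrary to the choice of $n$.
\end{proof}

\subsection{CM values}

Let $E_1,E_2$ have CM by the same field $K$, and assume that the pair avoids $t$. Choose pairwise non-proportional cyclic isogenies $\varphi_0,\dots,\varphi_{2j}$ from $E_1$ to $E_2$, of degrees $N_0,\dots,N_{2j}$. Write $\varphi_i=\varphi_0a_i$ with $a_i\in K^\times$. The numbers $u_i=a_i/\bar a_i$ are distinct, so the Vandermonde system
\begin{equation}\label{eq:weights}
\sum_{i=0}^{2j}r_iu_i^n=\begin{cases}1,&n=0,\\0,&0<|n|\leq j,\end{cases}
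\end{equation}
has a unique solution. It is rational, because the system is stable under complex conjugation. We view $\varphi_i$ as a point of $Y_0(N_i)$, which is defined over $H_{d_1,d_2}$. By \eqref{eq:order} it is neither a zero nor a pole of $\psi_{N_i}$. Put
\begin{equation}\label{eq:alpha}
\alpha(t;E_1,E_2)=\prod_{i=0}^{2j}\psi_{N_i}(\varphi_i)^{\,r_i/N_i^j}\in H_{d_1,d_2}^\times\otimes\Q .
\end{equation}

\begin{proposition}\label{prop:cm}
For every $\sigma\in\Gal(H_{d_1,d_2}/K)$ we have
\[
G_{j+1,t}(z_1^\sigma,z_2^\sigma)=\log|\alpha(t;E_1,E_2)^\sigma|^2 .
\]
\end{proposition}

\begin{proof}
The isogenies $\varphi_i^\sigma$ give the same $N_i$ and $r_i$, so we may assume $\sigma=1$. At the point $\varphi_i$, the integrand of \eqref{eq:bor} is
\begin{equation}\label{eq:integrand}
v\sum_{x\in L}\sum_m c(-m)\,U\big((x,\varphi_i),mN_i\big)\,e(-m\tau)\,e\big(Q(x_{z^\perp})\tau+Q(x_z)\bar\tau\big).
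\end{equation}
Write $x_{z^\perp}=\varphi_0\xi$ with $\xi\in K\otimes\R$, and let $y=Q(x_{z^\perp})=N_0|\xi|^2$. Then
\[
(x,\varphi_i)^2/N_i=N_0\big(\xi^2u_i^{-1}+2|\xi|^2+\bar\xi^2u_i\big).
\]
Hence \eqref{eq:weights} gives
\[
\sum_i\frac{r_i}{N_i^j}U\big((x,\varphi_i),mN_i\big)=\sum_{n=0}^j\binom{j+n}{2n}\binom{2n}{n}y^n(-m)^{j-n},
\]
which is \eqref{eq:rc} for $w=1$.

Let $P=L\cap z^\perp$, and let $P^\perp$ be its orthogonal complement in $L$. Both have rank two, and $\theta_L(\tau,z)=\langle\theta_P,\theta_{P^\perp}\rangle$. We have shown that the sum of the functions \eqref{eq:integrand} with weights $r_i/N_i^j$ is $\langle[f,\theta_P]_j,\theta_{P^\perp}\rangle$. According to \cite[Lemma 3.3]{BEY},
\[
[f,\theta_P]_j=(4\pi)^{-j}(R^jf)\,\theta_P+R(h),
\]
where $h$ is a linear combination of the products $(R^af)(R^b\theta_P)$ with $a+b=j-1$. Since $R\theta_{P^\perp}=0$, the last term contributes $R\langle h,\theta_{P^\perp}\rangle$. By Stokes' theorem, its integral over the fundamental domain truncated at height $v$ is, up to sign, $v^{-2}$ times the zeroth Fourier coefficient of $\langle h,\theta_{P^\perp}\rangle$. That coefficient is $O(v)$, so the contribution vanishes in the limit. The assertion now follows from \eqref{eq:lift} and \eqref{eq:bor}.
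\end{proof}

\begin{proof}[Proof of {\rm (i)$\Rightarrow$(ii)} in Theorem \ref{thm:main}]
As $\ell\nmid d_1d_2$, the module $\Hom(E_1,E_2)\otimes\Z_\ell$ is free of rank one over $\calO_K\otimes\Z_\ell$, and the degree form is non-degenerate modulo $\ell$. Modulo $\ell$ there are at least $\ell-1>2j+1$ anisotropic lines. Choose the $\varphi_i$ as primitive vectors which lift distinct anisotropic lines. Then the $N_i$, the $u_i$, and the differences of the $u_i$ are units at $\ell$. Thus $r_i\in\Z_{(\ell)}$. By Lemma \ref{lem:integral}, the element \eqref{eq:alpha} lies in $H_{d_1,d_2}^\times\otimes\Z_{(\ell)}$, and Proposition \ref{prop:cm} gives (ii).
\end{proof}

\section{CM cycles in \'etale cohomology}\label{sec:etale}

From now on we fix a prime $\ell>k$. We use continuous \'etale cohomology \cite{Ja}. We write $G_F$ for the absolute Galois group of a field $F$, and $c\in G_\Q$ for complex conjugation.

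\subsection{The Galois representation}

Let $\calM$ be the moduli stack of elliptic curves over $\Z[1/6\ell]$. Since $\ell\geq5$, its cohomology can be computed by taking invariants on the modular curve of level $3$. Let $\LL$ be the lisse sheaf with stalks
\[
\LL_E=\Sym^{2j}(T_\ell E)(-j).
\]
The Weil pairing induces a perfect symmetric pairing $(\cdot,\cdot)$ on $\LL$. An isogeny $\varphi$ induces a map $\varphi_*=\Sym^{2j}\varphi$ on stalks, whose adjoint is $\hat\varphi_*$. The geometric monodromy representation of $\LL/\ell$ is irreducible and nontrivial. Hence the geometric cohomology of $\LL$ and of $\LL/\ell^\nu$, with or without compact support, is concentrated in degree one. Put
\[
\calH=H^1(\calM_{\bar\Q},\LL(1)),\qquad \calH_c=H^1_c(\calM_{\bar\Q},\LL(1)).
\]
These are free $\Z_\ell$-modules, and their formation commutes with reduction modulo $\ell^\nu$. Let $\Lambda$ be the image of $\calH_c$ in $\calH$, and put $V=\Lambda\otimes\Q$. Poincar\'e duality gives a pairing $\langle\cdot,\cdot\rangle\colon\calH\times\calH_c\to\Z_\ell(1)$. It induces a pairing on $\Lambda$ which is non-degenerate on $V$.

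Let $\calT_m$ be the stack of isogenies $\varphi\colon E_1\to E_2$ of degree $m$. Together with $\varphi_*$ it defines the Hecke operator $T_m$ on cohomology, which is self-adjoint on $V$. We use the following standard facts, see \cite{De} and \cite[Section 4]{Ri}.
\begin{enumerate}
\item There is an orthogonal decomposition $V\otimes\bar\Q_\ell=\bigoplus_gV_g$ over the normalized eigenforms $g\in S_k$. The space $V_g$ has dimension two, $T_m$ acts on it by $a_m(g)$, and $c$ has eigenvalues $1$ and $-1$. The quotient $(\calH/\Lambda)\otimes\Q$ is $\Q_\ell(-j)$.
\item For a prime $q\nmid6\ell$, the modules $\calH$ and $\calH_c$ are unramified at $q$ and agree with the cohomology of $\calM_{\bar\F_q}$. On $V$, the arithmetic Frobenius has weight $-1$ and satisfies
\begin{equation}\label{eq:es}
T_q=q^j\big(\Fr_q+q\Fr_q^{-1}\big).
\end{equation}
\item Forms of level one have no complex multiplication. Hence the Zariski closure of the image of $G_\Q$ on $V_g$ contains $\SL(V_g)$.
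\end{enumerate}
In particular, no positive power of $\Fr_q$ fixes a nonzero element of $\calH$.

Let $\T$ be the Hecke ring acting on $S_k$, and put $M=\dim S_k<\ell$. The operators $T_1,\dots,T_M$ form a $\Z$-basis of $\T$, and $\T\otimes\Z_\ell$ acts faithfully on $\Lambda$.

\subsection{CM cycles}\label{sec:cycles}

Fix an imaginary quadratic field $K\subset\C$. Let $E$ have CM by $\calO_d\subset K$, normalized by the action on the Lie algebra, and take $\sqrt d\in\uhp$. As an endomorphism of trace zero, $\sqrt d$ defines an element of $\Sym^2(T_\ell E)(-1)$. Let $v_E\in\LL_E$ be its $j$-th power. Then
\[
(v_E,v_E)=b\,|d|^j
\]
with a constant $b\in\Q^\times$ depending only on $j$. We write $[E]$ for the pair $(E,v_E)$. A \emph{CM cycle} is an integral combination of these symbols. The group $G_K$ acts by $[E]^\sigma=[E^\sigma]$, and the Hecke operators act by
\[
T_m[E]=\sum_{\varphi\colon E\to E'}(E',\varphi_*v_E)=\sum_{\varphi\colon E\to E'}m^j(d/d')^{j/2}[E'].
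\]
Here $\varphi$ runs over the quotients of $E$ by its subgroups of order $m$, and $d'$ is the discriminant of $E'$. The coefficients are integers. We extend
\[
\calG([E_1],[E_2])=(d_1d_2)^{j/2}G_{j+1}(z_1,z_2)
\]
bilinearly. For pairs which avoid a Hecke operator $t$ we then have
\begin{equation}\label{eq:adjoint}
\calG(t[E_1],[E_2])=(d_1d_2)^{j/2}G_{j+1,t}(z_1,z_2)=\calG([E_1],t[E_2]).
\end{equation}

Let $F\supset K$ be a number field. Push-forward along the maps from points to $\calM$ attaches to a $G_F$-invariant CM cycle $\fz$ a class in $H^2_c(\calM_F,\LL(1))=H^1(F,\calH_c)$. We write $\kappa(\fz)$ for its image in $H^1(F,\Lambda)$ or in $H^1(F,V)$. The map $\kappa$ commutes with Hecke operators and with the Galois action.

For a finite $G_F$-stable set $S$ of points there is the Gysin sequence
\begin{equation}\label{eq:gysin}
0\longrightarrow H^1(\calM_F\setminus S,\LL(1))\longrightarrow\Big(\bigoplus_{E\in S}\LL_E^{\Aut E}\Big)^{G_F}\longrightarrow H^1(F,\calH).
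\end{equation}
We normalize the residue map so that the last arrow is the push-forward used above. It is injective because $H^1(\calM_F,\LL(1))=\calH^{G_F}=0$. The same constructions apply to combinations of pairs $(E,v)$ over finite fields of characteristic prime to $6\ell$, and they are compatible with specialization.

If $t$ is a relation, then $t\Lambda=0$. Hence $t\fz$ is the residue of a unique class $\Xi_{t\fz}$. Let $\fz'=\sum n_{E'}[E']$ be a CM cycle whose points are defined over $F$ and lie outside the support of $t\fz$. We define
\[
\eps(t\fz,\fz')=\sum_{E'} n_{E'}\,\big(\Xi_{t\fz}|_{E'},v_{E'}\big)\in H^1(F,\Z_\ell(1))=\varprojlim_\nu F^\times/F^{\times\ell^\nu}.
\]
We write this group additively. The symbol $\eps$ is bilinear, and it is equivariant for $\Gal(F/K)$ when $F/K$ is Galois.

\subsection{Comparison with the Green function}

\begin{theorem}\label{thm:comp}
Let $t$ be a relation, and let $E_1,E_2$ be CM elliptic curves of the same discriminant $d$ which avoid $t$. There is an $\alpha\in H_d^\times\otimes\Q$ such that
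\[
\calG(t[E_1^\sigma],[E_2^\sigma])=\log|\alpha^\sigma|^2\qquad\text{for all }\sigma\in\Gal(H_d/K),
\]
and such that the class $\eps(t[E_1],[E_2])-b\cdot\alpha$ in $H^1(H_d,\Q_\ell(1))$ comes from $H^1(\Q,\Q_\ell(1))$.
\end{theorem}

\begin{proof}
We first let both curves vary. Let $\W$ be the sheaf on $\calM\times\calM$ with stalks $\Hom(\LL_{E},\LL_{E'})\otimes\Q$. The map $\calT_m\to\calM\times\calM$ is finite and unramified over $\Q$, and the universal isogeny gives a section of $\W$ on $\calT_m$. By push-forward we obtain a class $[\calT_m]$ of degree two with coefficients in $\W(1)$, supported on the image of $\calT_m$.

By the K\"unneth formula, the geometric cohomology of $\W$ is concentrated in degree two. Therefore $H^1(\calM^2_\Q,\W(1))=0$, and $H^2(\calM^2_\Q,\W(1))$ injects into
\[
H^2(\calM^2_{\bar\Q},\W(1))=\Hom(\calH_c,\calH)\otimes\Q .
\]
The image of $\sum\lambda_m[\calT_m]$ is the map induced by $t$, which is zero. So $\sum\lambda_m[\calT_m]$ is the boundary of a unique class
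\[
\Xi\in H^1(\calU,\W(1)),
\]
where $\calU\subset\calM_\Q^2$ is the open substack of pairs avoiding $t$. By uniqueness, interchanging the two factors replaces $\Xi$ by its adjoint. If we restrict $\Xi$ to $\{E_1\}\times\calM$ and apply it to $v_{E_1}$, we get a class with residue $t[E_1]$. Consequently
\begin{equation}\label{eq:epsxi}
\eps(t[E_1],[E_2])=\big(\Xi|_{(E_1,E_2)}\,v_{E_1},\,v_{E_2}\big).
\end{equation}

Next we restrict to modular curves. The degree form on $\Hom(E_1,E_2)$ is primitive, so it represents infinitely many primes. Let $N$ be one of them. Over the preimage of $\calU$ in $\calT_N$, with universal isogeny $\varphi$, we have the class
\[
\eps_N=\tr(\hat\varphi_*\circ\Xi)
\]
of degree one with coefficients in $\Q_\ell(1)$. The local branches of the $\calT_m$ through a point $(E,E')$ are indexed by the isogenies $x\colon E\to E'$. The branches of two non-proportional isogenies meet transversally, because a non-scalar elliptic matrix has derivative different from $1$ at its fixed point. Since $\tr(\hat\varphi_*x_*)=U(\tr(\hat\varphi x),N\deg x)$, the residues of $\eps_N$ on $Y_0(N)$ are given by \eqref{eq:order}.

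Thus the difference between $\eps_N$ and the Kummer class of $\psi_N$ has residues only at the two cusps. They are equal, since $\eps_N$ and $\operatorname{div}(\psi_N)$ are invariant under the Fricke involution. Their sum is zero, so both vanish. The difference therefore lies in
\[
H^1(X_0(N)_\Q,\Q_\ell(1))=H^1(\Q,\Q_\ell(1)).
\]
This equality holds because the Tate module of $J_0(N)$ has no nonzero $G_\Q$-invariants.

Finally, choose $\varphi_0,\dots,\varphi_{2j}$ of distinct prime degrees $N_i$, and let $r_i$ be given by \eqref{eq:weights}. The group $K^\times$ acts on $\LL_{E_1}\otimes\bar\Q_\ell$ by the characters $a\mapsto\Norm(a)^j(a/\bar a)^n$ with $|n|\leq j$, and $v_{E_1}$ spans the eigenspace for $n=0$. Hence $\sum_ir_iN_i^{-j}\hat\varphi_{i,*}$ maps $v_{E_2}$ to $v_{E_1}$ and annihilates the orthogonal complement of $v_{E_2}$. Together with \eqref{eq:epsxi} this gives
\[
\eps(t[E_1],[E_2])=b\,|d|^j\sum_i\frac{r_i}{N_i^j}\,\eps_{N_i}(\varphi_i).
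\]
In view of Proposition \ref{prop:cm} and \eqref{eq:adjoint}, the element $\alpha=\alpha(t;E_1,E_2)^{|d|^j}$ has the required properties.
\end{proof}

\section{The reciprocity law}\label{sec:rec}

We begin with a form of duality over finite fields.

\begin{lemma}\label{lem:dual}
Let $\F$ be a finite field of characteristic prime to $6\ell$ which contains $\mu_{\ell^\nu}$, and let $\Phi$ be its Frobenius. Let $\tilde h\in H^1(\calM_\F,\LL/\ell^\nu(1))$ have geometric class $h\in\calH/\ell^\nu$. Let $(E,v)$ be defined over $\F$, with class $\kappa_c\in H^1(\F,\calH_c)$. Then, with a universal sign,
\[
(\tilde h|_E,v)(\Phi)=\pm\langle h,\kappa_c(\Phi)\rangle\qquad\text{in }\Z/\ell^\nu(1).
\]
\end{lemma}

\begin{proof}
Both sides compute the cup product of $\tilde h$ with the class of $(E,v)$ in
\[
H^3_c(\calM_\F,\Z/\ell^\nu(2))=H^1(\F,\Z/\ell^\nu(1))=\Z/\ell^\nu(1).
\]
For the left hand side this is the projection formula. For the right hand side it is the multiplicativity of the Hochschild--Serre spectral sequence.
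\end{proof}

Let $\fz,\fz'$ be CM cycles. We assume that they are in \emph{general position}. By this we mean that the support of $\fz'$ meets neither the support of $T_n\fz$ for any $n\leq M$, nor the complex conjugate of the support of $\fz$. Let $F$ be a ring class field of $K$ over which all these points are defined.

A prime $q\nmid6\ell$, unramified in $F$ and equipped with a place $\fq$ of $\bar\Q$ above it, is called \emph{$\nu$-admissible} if
\[
\Fr_q|_F=c|_F,\qquad q\equiv-1\pmod{\ell^\nu},\qquad T_q\in\ell^\nu\T,
\]
where $\Fr_q$ is a Frobenius element at $\fq$. Such a prime is inert in $K$, and the residue field of $F$ at $\fq$ is $\F_{q^2}$. There is an integral combination $t_0$ of $T_1,\dots,T_M$ such that
\[
t_q=T_q-\ell^\nu t_0
\]
is a relation. By \eqref{eq:es}, the element $\Phi=\Fr_q^2$ acts trivially on $\Lambda/\ell^\nu$. So a class in $H^1(F,\Lambda)$ which is unramified at $\fq$ has a well defined value in $\Lambda/\ell^\nu$ at $\Phi$. Likewise, an element $\eps\in H^1(F,\Z_\ell(1))$ which is a unit at $\fq$ has a value $\eps(\Phi)\in\Z/\ell^\nu(1)$. This is its $\ell^\nu$-th power residue symbol.

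\begin{theorem}\label{thm:rec}
There is a finite set of primes, independent of $\nu$, with the following property. If $q$ is $\nu$-admissible and outside this set, then $\eps(t_q\fz,\fz')$ is a unit at $\fq$, and
\[
\eps(t_q\fz,\fz')(\Phi)=\pm\big\langle\Fr_q\cdot\kappa(\fz)(\Phi),\ \kappa(\fz')(\Phi)\big\rangle\qquad\text{in }\Z/\ell^\nu(1).
\]
\end{theorem}

\begin{proof}
We denote reduction at $\fq$ by a tilde. The curves in $\fz$ have supersingular reduction, so each of their $q+1$ isogenies of degree $q$ reduces to the relative Frobenius. On Tate modules the relative Frobenius agrees with transport by $\Fr_q$. Taking the Tate twist in $\LL$ into account, we obtain
\begin{equation}\label{eq:kronecker}
\widetilde{t_q\fz}=\ell^\nu\fy,\qquad\text{where}\quad
\fy=\frac{q+1}{\ell^\nu}\,q^j\Fr_q\tilde\fz-\widetilde{t_0\fz}.
\end{equation}
The support of $\Fr_q\tilde\fz$ is contained in the reduction of the complex conjugate of the support of $\fz$. Let $S$ be the union of the supports of $T_q\fz$ and of the $T_n\fz$ with $n\leq M$. By general position, after excluding finitely many $q$ the reduction of $S$ is disjoint from that of the support of $\fz'$.

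Choose a totally ramified extension of $F_\fq$, with ring of integers $R$, over which all these curves are defined and have good reduction. This is possible because the ring class extension of conductor $q$ is totally ramified at $\fq$, and $q\geq5$. Let $\calU_R$ be the complement of the closure of $S$ in $\calM_R$. By purity, the obstruction to extending $\Xi_{t_q\fz}$ to $\calU_R$ is a global section of $\LL$ on the special fibre, and hence is zero.

The boundary of the extended class is the class of the closure of $t_q\fz$. Indeed, the two agree on the generic fibre, and cohomology with support in closed points of $\calM_R$ vanishes in degree two. It follows that $\eps(t_q\fz,\fz')$ is a unit at $\fq$. Its reduction is the value on $\tilde\fz'$ of a class $\tilde\Xi$ on the special fibre, defined over $\F_{q^2}$, whose residue is $\ell^\nu\fy$.

Modulo $\ell^\nu$ this residue vanishes. Hence $\tilde\Xi$ modulo $\ell^\nu$ extends to a class $\tilde h$ on $\calM_{\F_{q^2}}$. We compute its geometric class. Choose a class $\eta$ over $\bar\F_q$ with residue $\fy$. Over $\bar\F_q$ we can write $\tilde\Xi=\ell^\nu\eta+h$ with $h\in\calH$, and $h$ modulo $\ell^\nu$ is the geometric class of $\tilde h$. As $\tilde\Xi$ is fixed by $\Phi$,
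\begin{equation}\label{eq:h}
(\Phi-1)h=-\ell^\nu(\Phi-1)\eta .
\end{equation}
Up to sign, $(\Phi-1)\eta$ represents the class of $\fy$ in $H^1(\F_{q^2},\calH)=\calH/(\Phi-1)\calH$. Let $x\in\Lambda$ be the value at $\Phi$ of a cocycle representing $\kappa(\fz)$. Then \eqref{eq:kronecker} shows that
\[
(\Phi-1)\eta\in\pm\Big(\frac{q+1}{\ell^\nu}q^j\Fr_q-t_0\Big)x+(\Phi-1)\calH .
\]
On $\Lambda$ we have $\ell^\nu t_0=T_q$, and \eqref{eq:es} gives
\[
(q+1)q^j\Fr_q-T_q=q^{j+1}(\Phi-1)\Fr_q^{-1}.
\]
We insert this into \eqref{eq:h} and cancel $\Phi-1$, which is injective on $\calH$. The result is
\[
h\equiv\pm q^{j+1}\Fr_q^{-1}x\equiv\pm\Fr_qx\pmod{\ell^\nu\calH}.
\]
Now apply Lemma \ref{lem:dual} to $\tilde h$ and the points of $\tilde\fz'$.
\end{proof}

\section{The converse theorem}\label{sec:converse}

\subsection{Evaluating cohomology classes}

Let $\Omega\subset G_K$ be the subgroup which acts trivially on $\Lambda$ and on the maximal abelian extension $K^{\mathrm{ab}}$. It is normal in $G_\Q$. If $F$ is a ring class field of $K$, a class $x\in H^1(F,V_g)$ restricts to a $G_F$-equivariant homomorphism $x\colon\Omega\to V_g$. The following lemma is standard in the theory of Euler systems.

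\begin{lemma}\label{lem:span}
Let $X\subset H^1(F,V_g)$ be a subspace of finite dimension. The maps $x\mapsto x(\tau)$ with $\tau\in\Omega$ span $\Hom(X,V_g)$.
\end{lemma}

\begin{proof}
Let $F_\infty$ be the extension of $F$ cut out by $V$. The Lie algebra of $\Gal(F_\infty/F)$ acts faithfully and semisimply on $V$, without trivial constituent. Its cohomology with coefficients in $V_g$ therefore vanishes, and by \cite[Chapter V]{La} so does $H^1(\Gal(F_\infty/F),V_g)$. Moreover, $G_F$ acts trivially on $\Gal(K^{\mathrm{ab}}F_\infty/F_\infty)$, so this group has no nonzero equivariant homomorphism to $V_g$. Hence restriction to $\Omega$ is injective on $H^1(F,V_g)$.

The span in question is a $G_F$-submodule of $\Hom(X,V_g)$, and $V_g$ is irreducible under $G_F$. If the span were a proper submodule, then by Schur's lemma it would be annihilated by evaluation at some $x\neq0$. This contradicts the injectivity.
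\end{proof}

We write $\kappa_g$ for the component of $\kappa$ in $V_g$.

\begin{lemma}\label{lem:new}
Let $\fz$ be a CM cycle supported on points of discriminant $d$, with $\kappa_g(\fz)\neq0$. There are infinitely many primes $p$, inert in $K$, with the following properties. We have $a_p(g)\neq0$, and for some $E'$ of discriminant $dp^2$ the class $\kappa_g([E'])$ is not fixed by the subgroup $C_p$ of squares in $\Gal(H_{dp^2}/H_d)$.
\end{lemma}

\begin{proof}
The group $G_{K^{\mathrm{ab}}}$ acts irreducibly on $V_g$, so its image spans $\End(V_g)$. Hence it contains an element $\gamma$ such that $c\gamma$ has nonzero trace on $V_g$. By the Chebotarev theorem there is a sequence of inert primes $p\nmid d$ along which, $\ell$-adically, $p+1$ tends to zero and $a_p(g)$ tends to a nonzero limit.

The group $C_p$ is cyclic, and $(p+1)/\#C_p$ divides $6$. It acts freely on the points of discriminant $dp^2$, and it fixes the cycle $T_p\fz$, which is supported on such points. Suppose that it fixes all the classes $\kappa_g([E'])$. Then
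\[
a_p(g)\,\kappa_g(\fz)=\#C_p\cdot\kappa_g(\fz_p)
\]
for some integral CM cycle $\fz_p$. By Lemma \ref{lem:span} we can fix $\tau\in\Omega$ with $\kappa_g(\fz)(\tau)\neq0$. The vectors $\kappa_g(\fz_p)(\tau)$ lie in the projection of $\Lambda$ to $V_g$, which is bounded. Since $\#C_p$ tends to zero, the displayed identity holds for only finitely many primes of the sequence.
\end{proof}

\subsection{Proof of Theorem \ref{thm:abel}}

Suppose that $t\kappa_g(\fz)\neq0$ for some eigenform $g$. Let $p$ and $p'$ be distinct primes as in Lemma \ref{lem:new}, both larger than $\ell$, than $|d|$, and than every $m$ with $\lambda_m\neq0$. For $1\leq m\leq M$ put
\[
\fz_m=T_mT_{p'}\,t\,T_p\fz .
\]
Then $\kappa_g(\fz_1)\neq0$. Let $E'$ denote any curve of discriminant $dp^2$.

The prime $p'$ serves to avoid singularities. An isogeny between curves whose orders are maximal at the inert prime $p'$ has degree of even $p'$-adic valuation. On the other hand, every Hecke operator $T_n$ which connects $\fz$ or $T_p\fz$ with $E'$ below has $\ord_{p'}(n)=1$. It follows that all pairs to which we apply the hypothesis, \eqref{eq:adjoint}, or Theorem \ref{thm:comp} avoid the relevant operator. For the same reason $\fz_m$ and $[E']$ are in general position.

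Fix a ring class field $F$ over which all curves are defined that have an isogeny of degree at most $M^2p^2p'\max\{n:\lambda_n\neq0\}$ to a curve of discriminant $d$. Let $s$ be a square in $\Gal(F/H_d)$ whose restriction generates $C_p$. It fixes the cycles $\fz_m$. Put
\[
\fz'=(s-1)[E'].
\]

\medskip\noindent
\emph{Step 1: The residue symbols have bounded order.}
Let $q$ be a sufficiently large $\nu$-admissible prime. Let $F'$ be the ring class field whose conductor is $q$ times that of $F$. The extension $F'/F$ is cyclic of degree $q+1$ and totally ramified at $\fq$. We have
\[
T_q[E']=\sum_{\rho\in\Gal(F'/F)}[E'']^\rho
\]
for a curve $E''$ of discriminant $dp^2q^2$. By \eqref{eq:adjoint},
\[
\calG(t_q\fz_m,[E'])=\sum_{\rho}\calG\big(t\fz,\,T_mT_pT_{p'}[E'']^\rho\big)-\ell^\nu\,\calG\big(t\fz,\,T_mT_pT_{p'}t_0[E']\big),
\]
and the same holds for all conjugates over $K$. The Hecke operators in the second argument have indices prime to $\ell$, so the hypothesis of the theorem applies to each term. Let $a$ be the bound for $\ord_\ell(r)$. We obtain $\beta\in F'^\times\otimes\Z_{(\ell)}$ and $\gamma\in F^\times\otimes\Z_{(\ell)}$ such that $\delta=\Norm_{F'/F}(\beta)\,\gamma^{-\ell^\nu}$ satisfies
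\[
\ell^a\,\calG(t_q\fz_m^\sigma,[E']^\sigma)=\log|\delta^\sigma|\qquad\text{for all }\sigma\in\Gal(F/K).
\]

Now apply Theorem \ref{thm:comp} to the relation $t_qT_mT_{p'}t$, to the points of $T_p\fz$, and to $E'$. All these points have discriminant $dp^2$. We find an $\alpha\in F^\times\otimes\Q$ with
\[
\calG(t_q\fz_m^\sigma,[E']^\sigma)=\log|\alpha^\sigma|^2,\qquad
\eps(t_q\fz_m,\fz')=(s-1)\,\eps(t_q\fz_m,[E'])=b\,(s-1)\alpha .
\]
All conjugates of $\zeta=\alpha^{2\ell^a}\delta^{-1}\in F^\times\otimes\Q$ have absolute value one. So $\zeta$ is inverted by $\sigma^{-1}c\sigma=c\sigma^2$ for every $\sigma\in\Gal(F/K)$. In particular, it is fixed by the square $s$. This shows that
\[
2\ell^a\,\eps(t_q\fz_m,\fz')=b\,(s-1)\delta\qquad\text{in }H^1(F,\Q_\ell(1)).
\]
The torsion subgroup of $H^1(F,\Z_\ell(1))$ is finite, and $F'/K$ is abelian. Hence there is a positive integer $A$, independent of $q$ and $\nu$, such that the image of $A\,\eps(t_q\fz_m,\fz')$ in $F^\times/F^{\times\ell^\nu}$ is represented by a norm from $F'$.

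By Theorem \ref{thm:rec} this class is a unit at $\fq$. As $F'/F$ is totally ramified at $\fq$, the local reciprocity map induces a surjection from $\F_{q^2}^\times\otimes\Z/\ell^\nu$ to $\Gal(F'/F)\otimes\Z/\ell^\nu$. Both groups have order $\ell^\nu$, so it is an isomorphism. Since the reciprocity map kills norms, we conclude that
\begin{equation}\label{eq:bounded}
A\cdot\eps(t_q\fz_m,\fz')(\Fr_q^2)=0\qquad\text{in }\Z/\ell^\nu(1).
\end{equation}

\medskip\noindent
\emph{Step 2: Passage to the limit.}
Let $\tau\in\Omega$. Consider the Galois closure over $\Q$ of the extension of $F(\mu_{\ell^\infty})$ cut out by $\Lambda$ and by cocycles representing $\kappa(\fz_m)$ and $\kappa(\fz')$. It is ramified at finitely many primes. By the Chebotarev theorem there is a sequence of primes $q$ whose Frobenius elements converge to $c\tau$ in its Galois group. Along this sequence $q$ tends to $-1$, and by \eqref{eq:es} the operator $T_q$ tends to zero in $\T\otimes\Z_\ell$. So for each $\nu$ almost all of these primes are $\nu$-admissible. Theorem \ref{thm:rec} and \eqref{eq:bounded} give in the limit
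\[
\big\langle c\cdot\kappa(\fz_m)((c\tau)^2),\ \kappa(\fz')((c\tau)^2)\big\rangle=0 .
\]
We have $\kappa(\fz_m)=T_m\kappa(\fz_1)$, and the projection to $V_g$ is a linear combination of $T_1,\dots,T_M$. Put $x=\kappa_g(\fz_1)$, and let $Y\subset H^1(F,V_g)$ be the span of the classes $(s-1)\kappa_g([E'])$ for all $E'$ of discriminant $dp^2$. Denote the action of $c$ on $H^1(F,V_g)$ by a bar, so that $x((c\tau)^2)=x(\tau)+c\,\bar x(\tau)$. We have proved that
\begin{equation}\label{eq:vanish}
\big\langle c\,x(\tau)+\bar x(\tau),\ y(\tau)+c\,\bar y(\tau)\big\rangle=0\qquad\text{for all }y\in Y,\ \tau\in\Omega .
\end{equation}

\medskip\noindent
\emph{Step 3: The contradiction.}
By the choice of $p$, the space $Y$ is nonzero. It is stable under $\Gal(F/K)$ and has no nonzero vector fixed by $s$. So it contains an eigenvector $y$ for a character $\chi$ with $\chi(s)\neq1$. Then $\chi^2\neq1$, since $s$ is a square. The class $\bar y$ is an eigenvector for $\chi^{-1}$, so $y$ and $\bar y$ are linearly independent. The classes $x$ and $\bar x$ are fixed by $s$. Hence the span $X$ of the four classes is the direct sum of the span of $x,\bar x$ and the span of $y,\bar y$.

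Consider the quadratic form
\[
B(h)=\big\langle c\,h(x)+h(\bar x),\ h(y)+c\,h(\bar y)\big\rangle
\]
on $\Hom(X,V_g)$. By \eqref{eq:vanish} it vanishes on the image of $\Omega$. This image is a subgroup, and it spans the whole space by Lemma \ref{lem:span}. Therefore $B=0$.

On the other hand, we can choose $h$ on the span of $x,\bar x$ with $c\,h(x)+h(\bar x)\neq0$. This is clear if $x$ and $\bar x$ are independent. Otherwise $\bar x=\pm x\neq0$, and we use that $c\pm1$ is nonzero on $V_g$. We may then put $h(\bar y)=0$ and choose $h(y)$ freely. As the pairing on $V_g$ is non-degenerate, some choice gives $B(h)\neq0$. This contradiction proves Theorem \ref{thm:abel}. \qed

\subsection{Non-vanishing of CM classes}

It remains to show that the classes of CM points detect every Hecke operator which is not a relation. Non-vanishing results for a fixed field $K$ are known under additional hypotheses, see for instance \cite{CH}. Since we are free to vary $K$, a direct argument suffices.

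\begin{proposition}\label{prop:nonzero}
Let $t$ be a Hecke operator. Assume that $t\kappa([E])=0$ in $H^1(H_d,V)$ for every CM elliptic curve $E$ whose discriminant $d$ is prime to $\ell$. Then $t$ is a relation.
\end{proposition}

\begin{proof}
Suppose not, and choose $h_0\in\Lambda$ with $h=th_0\neq0$.

The second closed commutator subgroup $G''$ of $G_\Q$ fixes every ring class field and has no nonzero invariants on $V$. Hence $(V/\Lambda)^{G''}$ is killed by some power $\ell^a$. By assumption, a $\Lambda$-valued cocycle representing $t\kappa([E])$ is the coboundary of some $w\in V$. Then $w$ is fixed by $G''$ modulo $\Lambda$, so $\ell^aw\in\Lambda$. If $\nu\geq a$ and $\Phi\in G_{H_d}$ acts trivially on $\Lambda/\ell^\nu$, it follows that
\begin{equation}\label{eq:small}
\langle h,\kappa([E])(\Phi)\rangle=\langle h_0,(\Phi-1)w\rangle\equiv0\pmod{\ell^{\nu-a}}.
\end{equation}

We now construct a curve for which this fails. Fix a trivialization of $\Z_\ell(1)$ over $\bar\Q$. Let $\pi$ be the geometric fundamental group of a component $\mathcal Y$ of the modular curve of level $3$. It surjects onto $\SL_2(\Z_\ell)$, and $h$ defines a nontorsion class in $H^1(\pi,\LL)$. For $\gamma\in\SL_2(\Z_\ell)$, the matrix $\gamma-\gamma^{-1}$ has trace zero, and its $j$-th symmetric power is a $\gamma$-invariant vector $v_\gamma\in\LL$. Hence
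\[
I(\gamma)=(h(\gamma),v_\gamma)
\]
is a class function on $\pi$ which does not depend on the cocycle representing $h$.

Since $H^1(\SL_2(\Z_\ell),\LL\otimes\Q)=0$, the restriction of $h$ to the kernel $\pi'$ of $\pi\to\SL_2(\Z_\ell)$ is a nonzero equivariant homomorphism. By irreducibility its image spans $\LL\otimes\Q$. Choose $\gamma\in\pi$ whose image has trace $1$. Then $v_\gamma\neq0$, and $I(n\gamma)=I(\gamma)+(h(n),v_\gamma)$ for $n\in\pi'$. So we may assume that $I(\gamma)\neq0$. Fix $\nu>a+\ord_\ell I(\gamma)$.

Let $F$ be a number field containing $\mu_{3\ell^\nu}$ such that $G_F$ acts trivially on $\Lambda/\ell^\nu$. The class $h$ modulo $\ell^\nu$ extends to a class $\tilde h$ on $\calM_F$, and then to a model over $\calO_F[1/n]$ for some multiple $n$ of $6\ell$. Together with the monodromy it defines a homomorphism from the fundamental group of the model of $\mathcal Y$ to $\LL/\ell^\nu\rtimes\SL_2(\Z/\ell^\nu)$. By the Chebotarev theorem for arithmetic schemes \cite[Chapter 9]{Se}, there is a closed point with prime residue field $\F_q$ whose Frobenius $\Phi$ is conjugate to $\gamma$ in this finite group.

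Let $\tilde E/\F_q$ be the corresponding elliptic curve, and let $\varpi$ be its Frobenius endomorphism. The trace and the norm of $\varpi$ are congruent to $1$ modulo $\ell$. So $\tilde E$ is ordinary, and the discriminant of $\Z[\varpi]$ is congruent to $-3$ modulo $\ell$. The canonical lift $E$ of $\tilde E$ is a CM elliptic curve of discriminant $d$ prime to $\ell$, and $H_d$ embeds into $\Q_q$. The $j$-th symmetric power of $\varpi-\bar\varpi$ is an integer multiple of $v_E$. Hence $I(\gamma)$ is congruent modulo $\ell^\nu$ to an integer multiple of $(\tilde h|_{\tilde E},v_E)(\Phi)$. By Lemma \ref{lem:dual} and \eqref{eq:small} it is divisible by $\ell^{\nu-a}$, contrary to the choice of $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The implication (i)$\Rightarrow$(ii) was proved in Section \ref{sec:borcherds}, and (ii)$\Rightarrow$(iii) is trivial. Assume (iii). Then the hypothesis of Theorem \ref{thm:abel} holds for $\fz=[E]$ whenever the discriminant of $E$ is prime to $\ell$. So $t\kappa([E])=0$ for all such $E$, and $t$ is a relation by Proposition \ref{prop:nonzero}.
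\end{proof}

\begin{thebibliography}{GKZ}

\bibitem[Bo1]{Bo1} R.~E. Borcherds, \emph{Automorphic forms with singularities on Grassmannians}, Invent. Math. 132 (1998), 491--562.

\bibitem[Bo2]{Bo2} R.~E. Borcherds, \emph{Correction to ``The Gross--Kohnen--Zagier theorem in higher dimensions''}, Duke Math. J. 105 (2000), 183--184.

\bibitem[BF]{BF} F. Brown and T.~J. Fonseca, \emph{Single-valued periods of meromorphic modular forms and a motivic interpretation of the Gross--Zagier conjecture}, arXiv:2508.04844.

\bibitem[BEY]{BEY} J.~H. Bruinier, S. Ehlen and T. Yang, \emph{CM values of higher automorphic Green functions for orthogonal groups}, Invent. Math. 225 (2021), 693--785; arXiv:1912.12084.

\bibitem[BLY]{BLY} J.~H. Bruinier, Y. Li and T. Yang, \emph{Deformations of theta integrals and a conjecture of Gross--Zagier}, arXiv:2204.10604.

\bibitem[BO]{BO} J.~H. Bruinier and K. Ono, \emph{Heegner divisors, $L$-functions and harmonic weak Maass forms}, Ann. of Math. 172 (2010), 2135--2181.

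\bibitem[CH]{CH} F. Castella and M.-L. Hsieh, \emph{Heegner cycles and $p$-adic $L$-functions}, Math. Ann. 370 (2018), 567--628.

\bibitem[Da]{Da} H. Darmon, \emph{A refined conjecture of Mazur--Tate type for Heegner points}, Invent. Math. 110 (1992), 123--146.

\bibitem[De]{De} P. Deligne, \emph{Formes modulaires et repr\'esentations $\ell$-adiques}, S\'eminaire Bourbaki, exp. 355 (1969); \emph{La conjecture de Weil I}, Publ. Math. IH\'ES 43 (1974), 273--307.

\bibitem[DK]{DK} C.~F. Doran and M. Kerr, \emph{A note on higher Green's functions}, arXiv:2509.02382.

\bibitem[Du]{Du} T. Du, \emph{Modularity of Heegner cycles and arithmetic inner products on Kuga--Sato varieties}, arXiv:2611.31153.

\bibitem[Gr]{Gr} B. Gross, \emph{Kolyvagin's work on modular elliptic curves}, in: $L$-functions and arithmetic, London Math. Soc. Lecture Note Ser. 153 (1991), 235--256.

\bibitem[GKZ]{GKZ} B. Gross, W. Kohnen and D. Zagier, \emph{Heegner points and derivatives of $L$-series II}, Math. Ann. 278 (1987), 497--562.

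\bibitem[GZ]{GZ} B. Gross and D. Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. 84 (1986), 225--320.

\bibitem[Ja]{Ja} U. Jannsen, \emph{Continuous \'etale cohomology}, Math. Ann. 280 (1988), 207--245.

\bibitem[La]{La} M. Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES 26 (1965).

\bibitem[Li]{Li} Y. Li, \emph{Algebraicity of higher Green functions at a CM point}, Invent. Math. 234 (2023); arXiv:2106.13653.

\bibitem[Ma]{Ma} B. Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES 47 (1977), 33--186.

\bibitem[MT]{MT} B. Mazur and J. Tate, \emph{Refined conjectures of the ``Birch and Swinnerton-Dyer type''}, Duke Math. J. 54 (1987), 711--750.

\bibitem[Me]{Me} A. Mellit, \emph{Higher Green's functions for modular forms}, arXiv:0804.3184.

\bibitem[Ne]{Ne} J. Nekov\'a\v r, \emph{Kolyvagin's method for Chow groups of Kuga--Sato varieties}, Invent. Math. 107 (1992), 99--125.

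\bibitem[Ri]{Ri} K. Ribet, \emph{Galois representations attached to eigenforms with Nebentypus}, in: Modular functions of one variable V, Lecture Notes in Math. 601 (1977).

\bibitem[Se]{Se} J.-P. Serre, \emph{Lectures on $N_X(p)$}, CRC Press, 2012.

\bibitem[Vi]{Vi} M. Viazovska, \emph{CM values of higher Green's functions}, arXiv:1110.4654.

\bibitem[Zh]{Zh} S. Zhang, \emph{Heights of Heegner cycles and derivatives of $L$-series}, Invent. Math. 130 (1997), 99--152.

\end{thebibliography}

\end{document}
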